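\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[mathscr]{euscript}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QM}{\mathsf{QM}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\vac}{\mathrm{vac}}
\newcommand{\Bun}{\mathrm{Bun}}
\DeclareMathOperator{\Hom}{Hom}
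\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{Quasimap critical cohomology as a Verma module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an isolated torus fixed point of a Nakajima quiver variety. We prove that the compactly supported critical cohomology of the space of quasimaps based at $p$ is a Verma module over the quantized Coulomb branch, as predicted by Bullimore, Dimofte, Gaiotto, Hilburn and Kim. This holds for every quiver and for all masses off finitely many explicit hyperplanes, so it covers integral masses at which the Verma module is reducible. An example shows that some masses must be excluded.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In this paper we identify the representation carried by the critical cohomology of based quasimaps to a Nakajima quiver variety $X$. Tamagni \cite{Tam} presented the space $\QM^p_d$ of degree $d$ quasimaps from $\mathbb{P}^1$ to $X$ with value $p$ at infinity as a global critical locus, so it carries a sheaf of vanishing cycles $\varphi$. When $p$ is an isolated fixed point of the flavor torus, Bullimore, Dimofte, Gaiotto, Hilburn and Kim \cite{BDGHK} predicted two things: the quantized Coulomb branch algebra acts on the cohomology of these spaces, and the result is a Verma module. An action was constructed by Botta and Tamagni \cite{BT}. Here we prove the second prediction.

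The case $X=\mathrm{Hilb}_n(\C^2)$ shows what is involved. Let $p$ be a monomial ideal, so that $\QM^p_d$ is a space of stable pairs with one leg. Put
\begin{equation}
\HH_p=\bigoplus_d H^\bullet_{c,\sT}(\QM^p_d,\varphi),
\end{equation}
where the torus $\sT$ acts with weights $t_1,t_2$ on $\C^2$ and rotates $\mathbb{P}^1$ with weight $\hbar=-t_1-t_2$. The Coulomb branch algebra is the spherical rational Cherednik algebra of $S_n$ \cite{KN}.

\begin{theorem}\label{thm:hilb}
Let $c\in\C$ be different from the numbers $-a/b$ with $1\le a<b\le n$. Then the specialization of $\HH_p$ at $t_1=c$, $\hbar=1$ is the Verma module attached to $p$.
\end{theorem}

The excluded numbers are the aspherical parameters of the Cherednik algebra \cite{BE}. The statement for an arbitrary quiver is Theorem \ref{thm:main}. It identifies the specialization of $\HH_p$ with the Verma module off a finite set of hyperplanes in the space of equivariant parameters, or \emph{masses}. When $X$ has finitely many fixed points, a convexity condition on the tangent weights is enough. For very general masses the Verma module is simple, and the question is one about characters. At integral masses there are many modules with the Verma character, and the theorem says which one the geometry produces. Section \ref{sect:hexagon} gives an isolated fixed point and a mass for which the cohomology is not even a highest weight module.

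The identification with Verma or dual Verma modules was known for Laumon spaces and their relatives, which are smooth \cite{FFFR,Nak,She}. Hilburn, Kamnitzer and Weekes \cite{HKW} constructed modules from fixed points in the zero section of $X$, and obtained the Verma modules of abelian theories. Zhou \cite{Zho} has an analogous statement in localized K-theory for his virtual Coulomb branch. Dinkins, Karpov and Krylov \cite{DKK} conjecture that traces on Verma modules are specialized vertex functions, and note that the modules of \cite{BT} can be seen to be Verma modules in some cases.

The proof runs as follows. Dimensional reduction and Webster's localization of Coulomb branches \cite{Web1,Web2} turn $\HH_p$ into an explicit functor on Lusztig's perverse sheaves. For a large mass, Braden's theorem reduces this functor to the case where $X$ is a point. That case follows from the Hikita conjecture for quivers, which is proved in the recent preprint \cite{OAI}. To move the mass back we use an argument modeled on root exchange for Whittaker models \cite{GGS}. We work with compact supports, which is the theory dual to that of \cite{BT}, and we construct the action directly from Hecke modifications. We do not use the results of \cite{BT} or compare the two constructions.

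\section{Preliminaries}

Varieties and coefficients are complex. The space of morphisms of all degrees between two complexes of sheaves is written $\Hom$.

\subsection{Nakajima quiver varieties}\label{sect:nak}

We follow the conventions of \cite{Tam}. Let $Q$ be any finite quiver, and put
\[
G=\prod_{i\in Q_0}GL(V_i),\qquad N=\bigoplus_{e\in Q_1}\Hom(V_{s(e)},V_{t(e)})\oplus\bigoplus_{i\in Q_0}\Hom(W_i,V_i).
\]
A point of $T^*N$ is a pair $x=(\xi_2,\iota)\in N$, $y=(\xi_3,\jmath)\in N^*$. The moment map vanishes when $\langle y,ax\rangle=0$ for all $a\in\mathfrak g$. The pair is stable if $\ker\jmath$ contains no nonzero graded subspace invariant under $\xi_2$ and $\xi_3$. The group $G$ acts freely on stable pairs, and $X=\mu^{-1}(0)^{st}/G$. Let $T\subset G$ be the diagonal torus, with Lie algebra $\mathfrak t$, coweight lattice $\Lambda$ and Weyl group $\mathfrak S$.

The flavor torus $\sA$ rescales the edges and the basis vectors of the $W_i$. It acts on $N$, and dually on $N^*$. A further factor $\C^\times_\hbar$ acts trivially on $N$ and with weight $-\hbar$ on $N^*$. Set $\sT=\sA\times\C^\times_\hbar$ and $R=H^\bullet_\sT(\mathrm{pt})=\C[\mathfrak a][\hbar]$. A \emph{mass} is a point $m\in\mathfrak a$. A subscript $m$ on an $R$-module denotes its fiber at $(m,1)$.

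Let $p=[x_0,y_0]$ be an isolated point of $X^\sA$. It is fixed by $\sT$. We may choose the representative so that there is a homomorphism $\rho:\sT\to T$ with $(\rho(t),t)$ fixing $(x_0,y_0)$. We let $\sT$ act on $N$, $N^*$ and $\mathfrak g$ through $(\rho(t),t)$. Put
\[
\gamma_p(m)=d\rho(m,1)+m\in\mathfrak t\oplus\mathfrak a .
\]
For a cocharacter $\sigma$ of $\sA$, let $\tilde\sigma=\rho\sigma+\sigma$ be its lift to $T\times\sA$. Thus $\gamma_p(m+n\sigma)=\gamma_p(m)+n\tilde\sigma$. We call $\sigma$ \emph{generic} if $\tilde\sigma$ has the same fixed vectors in $N\oplus\mathfrak g$ as $\sA$. The weights of $T_pX$ come in pairs $w$, $-w-\hbar$, and none is trivial on $\sA$.

We use two conditions on the mass.
\begin{itemize}
\item The mass $m$ is \emph{convex} at a set of isolated fixed points if there is a cocharacter $\sigma$ of $\sA$ such that, for all tangent weights $w$ at these points,
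\begin{equation}\label{eq:convex}
w(m,1)\in\Z_{\ge0}\ \Longrightarrow\ w(\sigma)>0 .
\end{equation}
We may take $\sigma$ generic. By the pairing of weights, $w(m,1)\in\Z_{<0}$ then implies $w(\sigma)<0$.
\item The mass $m$ is \emph{regular} at $p$ if, for each weight $\omega+k\hbar$ of $\sT$ on $N\oplus\mathfrak g$ with $0\ne\omega\in\mathfrak a^*$,
\begin{equation}\label{eq:regular}
\omega(m)\notin\{j\in\Z:|j|\le|k|+1\}.
\end{equation}
This excludes finitely many hyperplanes.
\end{itemize}
A regular mass is convex at $p$. Indeed, it suffices to choose $\sigma$ so that $\omega(\sigma)$ has the sign of $\re\omega(m)$ whenever the latter is nonzero.

\subsection{Critical cohomology of quasimaps}

Fix spaces $U_i$ of dimensions $d_i$. Let $\mathrm{Rep}_d$ be the space of maps $B_1:U\to U$, $I:V\to U$, $\alpha:U\to W$ at the vertices, $(B_2,J_3):U\to U\oplus V$ along the edges, and $(B_3,J_2):U\to U\oplus V$ against the edges. Consider the function
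\begin{equation}\label{eq:potential}
\mathscr W=\tr B_3([B_1,B_2]+IJ_3)+\tr J_2(B_2I-I\xi_2)+\tr\alpha I\iota-\tr\xi_3J_3I ,
\end{equation}
where $(\xi_2,\iota)=x_0$ and $(\xi_3,\jmath)=y_0$. By \cite[Theorem 2.1]{Tam}, $\QM^p_d$ is the critical locus of $\mathscr W$ on the quotient of the open set $\{\C[B_1]I(V)=U\}$ by $GL(U)\ltimes\Hom(U,V)$.

The torus $\sT$ acts on the target $X$, and $\C^\times_\hbar$ also rotates the source by $z\mapsto tz$, which rescales $(B_1,I)$. This action preserves $\mathscr W$. Let $\varphi=\varphi_{\mathscr W}\C$, normalized so that the vanishing cycle functor of the zero function is the identity. We do not shift by the dimension. Define
\[
\HH_{p,d}=H^\bullet_{c,\sT}(\QM^p_d,\varphi),\qquad \HH_p=\bigoplus_d\HH_{p,d}.
\]
The space $\QM^p_0$ is a point, and $\vac\in\HH_{p,0}=R$ is its unit class.

\subsection{The Coulomb branch and its Verma modules}

Let $\mathcal O=\C[[z]]$, and let $\mathcal R=\{([g],x)\in\mathrm{Gr}_G\times N(\mathcal O):x\in gN(\mathcal O)\}$. The quantized Coulomb branch algebra $\cA$ is the Borel--Moore homology of $\mathcal R$, equivariant for $(G(\mathcal O)\times\sA)\rtimes\C^\times_\hbar$, with the convolution product of \cite{BFN}. Our $\C^\times_\hbar$ acts by loop rotation alone. The extra weight $1/2$ used in \cite{BFN} only shifts the mass.

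The algebra $\cA$ lies in even degrees and contains $\Gamma=R[\mathfrak t]^{\mathfrak S}$. A point $\beta\in\mathfrak t+m$ defines a maximal ideal $\fm_\beta\subset\Gamma_m$. Let $h\in\Gamma$ be the sum of the coordinates on $\mathfrak t$. The components of $\mathrm{Gr}_G$ give a grading $\cA=\bigoplus_k\cA^k$, with $[h,a]=k\hbar a$ for $a\in\cA^k$. Classes over the orbit $\mathrm{Gr}^\nu$ have degree $h(\nu)$. Put
\[
\cJ=\sum_{k>0}\cA\cA^k,\qquad \mathcal B=\cA^0/(\cJ\cap\cA^0).
\]
The \emph{Verma module} attached to $p$ is
\begin{equation}
\Delta_m(p)=\cA_m\big/\big(\cA_m\cJ+\cA_m\fm_{\gamma_p(m)}\big).
\end{equation}

Let $\Lambda_1$ be the set of nonzero coweights with all entries in $\{0,1\}$. For $\nu\in\Lambda_1$ the orbit $\mathrm{Gr}^\nu$ is closed. Write $\cA(\nu)\subset\cA$ for the classes supported over it. The next lemma adapts an argument of Weekes \cite[Proposition 3.1]{Wee}.

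\begin{lemma}\label{lemma:minuscule}
We have $\cJ=\sum_{\nu\in\Lambda_1}\cA\,\cA(\nu)$, and $\Gamma\to\mathcal B$ is surjective.
\end{lemma}

\begin{proof}
The filtration by orbit closures has graded pieces $\mathrm{gr}_\lambda\cA=R[\mathfrak t]^{\mathfrak S_\lambda}[\mathcal R_\lambda]$, with $\lambda$ dominant. If no weight of $N$ takes opposite signs on $\lambda'$ and $\lambda''$, the product $\mathrm{gr}_{\lambda'}\otimes\mathrm{gr}_{\lambda''}\to\mathrm{gr}_{\lambda'+\lambda''}$ is multiplication of polynomials, up to shifts of the variables by multiples of $\hbar$ \cite[Proposition 6.2]{BFN}.

Suppose that $\lambda$ has a positive entry, and let $\nu\in\Lambda_1$ be the indicator vector of the positive entries. Then $\lambda-\nu$ and $\nu$ are dominant and satisfy the sign condition. The invariants of $\mathfrak S_{\lambda-\nu}$ and of $\mathfrak S_\nu$ generate those of $\mathfrak S_\lambda$, as one sees on power sums. Hence $\mathrm{gr}_\lambda=\mathrm{gr}_{\lambda-\nu}\cdot\mathrm{gr}_\nu$. Every nonzero $\lambda$ with $h(\lambda)\ge0$ has a positive entry, so both claims follow by induction on $\lambda$.
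\end{proof}

The fiber of $\mathcal B$ at the origin of $\operatorname{Spec}R$ is the coordinate ring of the scheme-theoretic fixed locus of $h$ on the Coulomb branch. Hikita's conjecture \cite{Hik} for quivers is the following statement.

\begin{theorem}[{\cite[Theorem 1.1]{OAI}}]\label{thm:hikita}
The natural maps from $\C[\mathfrak t]^{\mathfrak S}$ to this ring and to $H^\bullet(X)$ are surjective and have the same kernel.
\end{theorem}

The framing in \cite{OAI} is $\Hom(V_i,W_i)$, and transposing all maps gives our convention. We use three consequences. A nonempty $X$ is connected. It has no odd cohomology. Finally, by Lemma \ref{lemma:minuscule} and the graded Nakayama lemma,
\begin{equation}\label{eq:hikita}
\dim\mathcal B_m\le\dim H^\bullet(X)\qquad\text{for every }m .
\end{equation}

We can now state our main result.

\begin{theorem}\label{thm:main}
Let $X$ be the Nakajima variety of any quiver, and let $p$ be an isolated point of $X^\sA$. Hecke modifications at $0\in\mathbb P^1$ make $\HH_p$ an $\cA$-module. Let $m$ be a mass which is convex at $p$.
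\begin{enumerate}
\item Each $\HH_{p,d}$ is free over $R$ near $(m,1)$, and $1\mapsto\vac$ defines a surjection
\[
\Delta_m(p)\longrightarrow(\HH_p)_m .
\]
\item This map is an isomorphism if $m$ is regular at $p$.
\item It is also an isomorphism if $X^\sA$ is finite and $m$ is convex at $X^\sA$.
\end{enumerate}
\end{theorem}

\subsection{Half-spaces}

One elementary fact is used throughout. If a function $f$ on $Y$ is given, write $Y^+=\{\re f\ge0\}$.

\begin{lemma}\label{lemma:half}
Let $\pi:Y\to S$ be a morphism, $K$ a constructible complex on $Y$, and $S'\subset S$ an open or closed subset. Suppose that every fiber over $S\setminus S'$ has an action of $\mathbb G_a$ for which $K$ is equivariant and $f(s\cdot y)=f(y)+s$. Then
\[
H^\bullet_c(Y^+,K)\simeq H^\bullet_c(\pi^{-1}(S')^+,K).
\]
\end{lemma}

\begin{proof}
Such a fiber is a product $f^{-1}(0)\times\C$, with $K$ pulled back from the first factor. A closed half-plane has no compactly supported cohomology. By base change, $\pi_!(K|_{Y^+})$ has zero stalks on $S\setminus S'$.
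\end{proof}

Since the proof is by stalks, the lemma also holds for quotient stacks and in equivariant cohomology. It applies in particular when $K$ is constant and the fibers in question are affine spaces on which $f$ is affine and nonconstant.

\section{Main construction}

Sections \ref{sect:reduction}--\ref{sect:local} construct the action and describe the specialized module in terms of sheaves on a vector space. Sections \ref{sect:point}--\ref{sect:finite} prove Theorem \ref{thm:main}, and Section \ref{sect:examples} contains consequences and examples.

\subsection{From quasimaps to sections}\label{sect:reduction}

Let $\Bun_d$ be the stack of tuples $\mathscr V=(\mathscr V_i)$ of vector bundles on $\mathbb P^1$, of degrees $-d_i$, with an identification $\mathscr V|_\infty=V$. Let $\Bun^-_d$ be the open substack where $H^0(\mathscr V(-1))=0$. It is of finite type. It is empty unless all $d_i\ge0$, and it is a point if $d=0$.

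Let $\cM_d\to\Bun_d$ parameterize sections $x$ of the associated bundle $N_{\mathscr V}$ with $x(\infty)=x_0$, and let $\cM_d^-$ be its part over $\Bun_d^-$. Extend the trivialization at $\infty$ to a neighborhood, expand $x=x_0+x_{-1}z^{-1}+\cdots$, and set
\begin{equation}
f=-\langle y_0,x_{-1}\rangle .
\end{equation}
Another extension changes $x_{-1}$ by an element of $\mathfrak gx_0$. Since the moment map vanishes at $p$, the function $f$ is well defined on $\cM_d$. It is $\sT$-invariant.

A quasi-compact open part of $\cM_d$ becomes a quasi-projective scheme after we add a trivialization to high order at $\infty$. It is the quotient of this scheme by a unipotent group, so the two have the same compactly supported cohomology up to an even shift. Cohomology with compact supports on all of $\cM_d$ means the colimit over such open parts.

\begin{prop}\label{prop:reduction}
Up to an even shift,
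\[
\HH_{p,d}\simeq H^\bullet_{c,\sT}\big((\cM_d^-)^+\big)\simeq H^\bullet_{c,\sT}(\cM_d^+).
\]
\end{prop}

This is a form of dimensional reduction; compare \cite{DP}.

\begin{proof}
Let $Y\subset Y'$ be the quotients by $GL(U)$ of the open subsets of $\mathrm{Rep}_d$ defined by $\C[B_1]I(V)=U$ and by $\C\langle B_1,B_2,B_3\rangle I(V)=U$. Both are smooth, and $Y'$ is projective over the affine quotient $Y_0$. The variety $Y$ is an affine bundle over the ambient stack of $\QM^p_d$. So $\HH_{p,d}$ is an even shift of $H^\bullet_{c,\sT}(Y,\varphi_{\mathscr W}\C)$.

\emph{The complement $Y'\setminus Y$.} Stratify it by the dimension vector of $U'=\C[B_1]I(V)\ne U$. On a stratum we may add maps $U/U'\to U'$ to $B_2,B_3$ and maps $U/U'\to V$ to $J_2,J_3$. This does not change which subspaces containing $U'$ are invariant, so it fibers the stratum in affine spaces. The function $\mathscr W$ is affine on each of them. If it were constant on one, we would have
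\[
[B_1,B_k]U'\subset U',\qquad B_kI(V)\subset U'\qquad(k=2,3).
\]
By induction on the power of $B_1$, this gives $B_kU'\subset U'$, which is impossible on $Y'$. Hence $\mathscr W$ has no critical points on $Y'\setminus Y$. By Lemma \ref{lemma:half}, $Y^+$ and $Y'^+$ have the same compactly supported cohomology.

\emph{Vanishing cycles and half-spaces.} Let $F$ be the constant sheaf on the closed set $Y'^+$, and let $i$ be the inclusion of $\mathscr W^{-1}(0)$. The Verdier dual of the usual formula for vanishing cycles \cite[Chapter VIII]{KS} reads $\varphi_{\mathscr W}\C=i^!F$. Rescaling $(B_1,I)$ acts on $Y_0$ with nonnegative weights and on $\mathscr W$ with weight one. The direct image of $F$ to $Y_0$ is conic for the resulting action of $\mathbb R_{>0}$. By the contraction principle \cite[Proposition 3.7.5]{KS}, both $H^\bullet_c(i^!F)$ and $H^\bullet_c(F)$ equal the compactly supported cohomology of its $!$-restriction to the fixed locus in $Y_0$. The natural map between them is therefore an isomorphism, also equivariantly. So far we have identified $\HH_{p,d}$ with $H^\bullet_{c,\sT}(Y^+)$.

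\emph{Removing half of the variables.} By \eqref{eq:potential}, $\mathscr W$ is affine in $(B_3,J_2,\alpha)$. Lemma \ref{lemma:half} removes these variables and leaves the locus
\[
[B_1,B_2]+IJ_3=0,\qquad B_2I=I\xi_2,\qquad I\iota=0,
\]
with the function $-\tr\xi_3J_3I$. The quotient of this locus by $GL(U)\ltimes\Hom(U,V)$ is $\cM_d^-$. This is the correspondence of \cite[Sections 3.1--3.2]{Tam} with the sections of $N^*_{\mathscr V}$ omitted, which uses only $H^0(\mathscr V(-1))=0$. Explicitly, $\mathscr V$ is the kernel of $(B_1-z,\ I)$. In the trivialization $v\mapsto((z-B_1)^{-1}Iv,\,v)$ near $\infty$, the section is
\[
x(z)=\big(\xi_2+J_3(z-B_1)^{-1}I,\ \iota\big).
\]
Hence the remaining function is $f$, and we have the first isomorphism.

\emph{The other bundles.} A nonempty fiber of $\cM_d\to\Bun_d$ is an affine space under $H^0(N_{\mathscr V}(-1))$. By Serre duality, the linear part of $f$ on it is, up to sign, the image of $y_0$ under the connecting map $N^*\to H^1(N^*_{\mathscr V}(-1))$. If it vanishes, then both $x_0$ and $y_0$ extend to global sections. In that case $\mathscr V$ embeds in $V\otimes\mathscr O_{\mathbb P^1}$ by \cite[Lemma 3.1]{Tam}, whose proof does not use the moment map. So $f$ is nonconstant on every nonempty fiber outside $\Bun_d^-$, and Lemma \ref{lemma:half} gives the second isomorphism.
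\end{proof}

\subsection{The action}\label{sect:action}

Let $\mathfrak Y$ and $\mathfrak R$ be the quotients of $N(\mathcal O)$ and $\mathcal R$ by $(G(\mathcal O)\times\sA)\rtimes\C^\times_\hbar$. Over $B\sT$, the stack $\mathfrak Y$ classifies a bundle on the formal disc with a section of the associated $N$-bundle. The stack $\mathfrak R$ classifies two such objects with an isomorphism on the punctured disc. It is a groupoid over $\mathfrak Y$. Its source and target maps $\mathsf s,\mathsf t$ are proper over each finite union of orbit closures in $\mathrm{Gr}_G$.

The finite-dimensional truncations of $N(\mathcal O)$ are smooth. An element $a\in\cA$ is therefore the same as a morphism $\mathsf t_!\C\to\C[k]$, defined on some such bounded part of $\mathfrak R$. In other words, it is a bivariant class for $\mathsf t$ in the sense of \cite{FM}. The convolution of \cite[Section 3]{BFN} is the product of bivariant classes, followed by proper pushforward along the composition map of the groupoid.

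Put $\cM=\bigsqcup_d\cM_d$. Restriction to the disc at $0$ maps $[\cM/\sT]$ to $\mathfrak Y$. Let $\mathcal H$ classify two points of $\cM$ with an isomorphism away from $0$. By gluing, $\mathcal H$ is the base change of $\mathfrak R$ along either projection. Also $\mathsf s^*f=\mathsf t^*f$, since $f$ only depends on a neighborhood of $\infty$. We let $a$ act by
\begin{equation}\label{eq:action}
H^\bullet_{c,\sT}(\cM^+)\xrightarrow{\ \mathsf s^*\ }H^\bullet_{c,\sT}(\mathcal H^+)\xrightarrow{\ a\ }H^\bullet_{c,\sT}(\cM^+),
\end{equation}
using the bounded part of $\mathcal H$ on which $a$ is defined. Products and proper pushforwards of bivariant classes commute with base change. Hence \eqref{eq:action} is an action of $\cA$, and by Proposition \ref{prop:reduction} it is an action on $\HH_p$. The subalgebra $\Gamma$ acts by the Chern classes of $\mathscr V|_0$. The vector $\vac$ has weight $\gamma_p(m)$, and $\cJ$ kills it because $\HH_{p,d}=0$ unless $d\ge0$. This defines the map in Theorem \ref{thm:main}.

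\subsection{From modules to sheaves}\label{sect:local}

Fix $m$ and a coset $\cc$ of $\Lambda$ in $\mathfrak t+m$. Values of $h$ on $\cc$ differ by integers, so we may compare them. Let $\bN\subset N$ and $\bg\subset\mathfrak g$ be the sums of the weight spaces whose weights are integral on $\cc$. Let $\bG$ be the Levi subgroup with Lie algebra $\bg$.

Suppose that $\beta\in\mathfrak t\oplus\mathfrak a$ has integer eigenvalues on $\bN\oplus\bg$. We write $\bN_{\beta\ge0}$, $\bg_{\beta<0}$ and so on for the corresponding sums of eigenspaces. Let $P_\beta$ be the parabolic subgroup with Lie algebra $\bg_{\beta\ge0}$, and put
\[
\pi_\beta:Y_\beta=\bG\times_{P_\beta}\bN_{\beta\ge0}\to\bN,\qquad L_\beta=\pi_{\beta*}\C[\dim Y_\beta]\in D^b_\bG(\bN).
\]
These are Lusztig's complexes. Each is self-dual and is a sum of shifts of simple perverse sheaves. By the relative hard Lefschetz theorem, $K[j]$ and $K[-j]$ occur equally often. The space $\Hom(L_\beta,L_{\beta'})$ is the equivariant Borel--Moore homology of $Y_\beta\times_\bN Y_{\beta'}$. It lies in degrees of one parity, since this variety is stratified by vector bundles over $\bG$-orbits in a product of two flag varieties.

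Let $\cL(\cc)$ be the category of finite sums of shifts of summands of the $L_\beta$ with $\beta\in\cc$. A \emph{representation} of $\cL(\cc)$ is a linear functor to finite-dimensional vector spaces which vanishes on each $\Hom$ space in high degrees. A simple perverse sheaf $K\in\cL(\cc)$ gives a simple representation $S_K$, which assigns to an object the multiplicity space of $K$ in it \cite[Section 8.6]{CG}. A \emph{weight module} is an $\cA_m$-module which is a direct sum of finite-dimensional generalized eigenspaces of $\Gamma_m$.

If $\gamma=\gamma_p(m)$ lies in $\cc$, then $x_0\in\bN_{\gamma=0}$, and $y_0$ pairs only with $\bN_{\gamma=-1}$. For $K\in D^b_\bG(\bN)$ define
\begin{equation}\label{eq:Phi}
\Phi_\gamma(K)=H^\bullet_c\big(\{x\in x_0+\bN_{\gamma<0}:\ \re\langle y_0,x\rangle\le0\},\ K\big).
\end{equation}
Below, sums over $\beta$ run over $\cc$ modulo the Weyl group of $\bG$.

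\begin{prop}\label{prop:local}
\begin{enumerate}
\item The assignment $F\mapsto\bigoplus_\beta F(L_\beta)$ is an equivalence from representations of $\cL(\cc)$ to weight modules with weights in $\cc$. The summand $F(L_\beta)$ is the generalized weight space of weight $\beta$, and $\cA(\nu)$ maps it to weights in $\beta+\mathfrak S\nu$. The module $\cA_m/\cA_m\fm_\beta^k$ corresponds to $\Hom(L_\beta,-)/\Hom(L_\beta,-)\fm_\beta^k$.
\item Let $\gamma=\gamma_p(m)\in\cc$. There is a map of $\cA_m$-modules $(\HH_p)_m\to\bigoplus_\beta\Phi_\gamma(L_\beta)$. If every $\Phi_\gamma(L_\beta)$ lies in degrees of one parity, this map is an isomorphism and each $\HH_{p,d}$ is free near $(m,1)$.
\item The space $\Phi_\gamma(L_\gamma)$ is a line in degree $\dim\bg_{\gamma<0}-\dim\bN_{\gamma\ge0}$, spanned by the image of $\vac$. Every other $\beta\in\cc$ with $\Phi_\gamma(L_\beta)\neq0$ has $h(\beta)<h(\gamma)$.
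\end{enumerate}
\end{prop}

Part 1 is due to Webster \cite{Web1,Web2}; see also \cite{VV}. We recall its proof by localization, because part 2 needs the same maps.

\begin{proof}
1. Let $\beta'\in\cc$. The vector field $(\beta',1)$ vanishes on $N(\mathcal O)$ along the sections $z^{\beta'}x$ with $x\in\bN_{\beta'\ge0}$. Embed $\bG$ in the loop group by $g\mapsto z^{\beta'}gz^{-\beta'}$. The zero set on $\mathrm{Gr}_G$ is then the disjoint union of the orbits $\bG\cdot z^{\beta'-\beta}\simeq\bG/P_\beta$. Hence the zero set on $\mathcal R$ is $\bigsqcup_\beta\pi_\beta^{-1}(\bN_{\beta'\ge0})$.

Restrict the bivariant class $a\in\cA$ to the zero set in the base $N(\mathcal O)$, and complete the equivariant parameters at $(\beta',1)$. By the localization theorem, the result is the pushforward of a unique class on the zero set in $\mathcal R$. After specializing $R$, its components are elements
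\[
a_{\beta'\beta}\in\widehat{\Hom}(L_\beta,L_{\beta'}).
\]
Here the completion of $\Gamma_m$ at $\beta$ is identified with that of $H^\bullet_\bG(Y_\beta)$, so that $\fm_\beta$ generates the ideal of positive degree classes.

The characterization of these classes is compatible with base change, products and proper pushforward. Therefore $(ab)_{\beta''\beta}=\sum_{\beta'}a_{\beta''\beta'}b_{\beta'\beta}$. The map $a\mapsto(a_{\beta'\beta})_\beta$ differs from the localization isomorphism in Borel--Moore homology by an invertible Euler class. Each bounded part of $\cA$ is finite over $\Gamma$ on both sides. We conclude that
\[
\cA_m/\cA_m\fm_\beta^k\simeq\bigoplus_{\beta'}\Hom(L_\beta,L_{\beta'})\big/\Hom(L_\beta,L_{\beta'})\fm^k_\beta .
\]
As $k$ varies, the modules on the left represent the weight space functor. So the natural operators between weight spaces are exactly the completed $\Hom$ spaces, which is the stated equivalence. The claim about $\cA(\nu)$ follows from the description of the zero set on $\mathrm{Gr}_G$.

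2. Let $\sT_m\subset\sT$ be the smallest subtorus whose Lie algebra contains $(m,1)$. Take a quasi-compact open part of $\cM$, and add a trivialization to order $n\gg0$ at $\infty$. A $\sT_m$-fixed point is then an equivariant object. Its trivialization extends uniquely to an equivariant one on $\mathbb P^1\setminus0$: we lift the homogeneous basis modulo $z^{-n}$ to a homogeneous basis over $\C[z^{-1}]$. The bundle is now a fixed point of $\mathrm{Gr}_G$, and the section is $z^\gamma x$ with $x\in x_0+\bN_{\gamma<0}$. So as the open part grows, the fixed loci exhaust
\[
\bigsqcup_\beta Z_\beta,\qquad Z_\beta=\pi_\beta^{-1}(x_0+\bN_{\gamma<0}).
\]
On $Z_\beta$ we have $f=-\langle y_0,x\rangle$ and $\sum_id_i=h(\gamma)-h(\beta)$. Moreover $H^\bullet_c(Z_\beta^+)[\dim Y_\beta]=\Phi_\gamma(L_\beta)$.

Restriction to the fixed locus gives an isomorphism
\begin{equation}\label{eq:restrict}
\HH_p\simeq\bigoplus_\beta H^\bullet_{c,\sT}(Z_\beta^+)\qquad\text{over the local ring of $R$ at }(m,1).
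\end{equation}
Replacing $n$ by $n+1$ multiplies it by the Euler class of $z^{-n}\mathfrak g$. This is a unit for $n\gg0$, and we divide by these units.

The map $Z_{\beta'}\to\mathfrak Y$ factors through the zero set used in part 1. The fixed locus in $\mathcal H$ over $Z_{\beta'}$ is the base change of the zero set in $\mathcal R$. So by base change, \eqref{eq:restrict} carries the operator \eqref{eq:action} to convolution with the localized classes of $a$.

Since $\sT_m$ acts trivially on $Z_\beta$, we have
\begin{equation}\label{eq:split}
H^\bullet_{c,\sT}(Z_\beta^+)\simeq H^\bullet_{c,\sT/\sT_m}(Z_\beta^+)\otimes H^\bullet_{\sT_m}(\mathrm{pt}).
\end{equation}
Forget the equivariance in the first factor and evaluate the second at $(m,1)$. This gives the required map of modules. If $H^\bullet_c(Z^+_\beta)$ lies in one parity, the first factor is free with fiber $H^\bullet_c(Z_\beta^+)$, which proves the rest of part 2.

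3. By Proposition \ref{prop:reduction} and localization, the part of $Z_\beta^+$ outside $\bigsqcup_d\Bun_d^-$ has zero localized cohomology. By \eqref{eq:split}, its ordinary compactly supported cohomology vanishes too. If $h(\beta)\ge h(\gamma)$, only the trivial bundle remains. It occurs only for $\beta=\gamma$, along the cell $\exp(\bg_{\gamma<0})\cdot(1,x_0)\subset Z_\gamma$. The function $f$ vanishes on this cell. So $\Phi_\gamma(L_\gamma)$ is a line in degree $2\dim\bg_{\gamma<0}-\dim Y_\gamma$, as claimed.
\end{proof}

We continue to write $\vac$ for the generator of $\Phi_\gamma(L_\gamma)$. The rest of the proof concerns the following property of $\gamma=\gamma_p(m)$ and a complex $K$.
\begin{enumerate}
\item[(P)] The map $\Hom(L_\gamma,K)\to\Phi_\gamma(K)$, $u\mapsto u\cdot\vac$, is surjective. Its kernel is spanned by the morphisms which factor through some $L_{\gamma+\nu}$ with $\nu\in\Lambda_1$.
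\end{enumerate}

\subsection{The case of a point}\label{sect:point}

\begin{lemma}\label{lemma:point}
If $X$ is a point, then \textnormal{(P)} holds for all $K\in\cL(\gamma+\Lambda)$.
\end{lemma}

\begin{proof}
Let $M=\bigoplus_\beta\Phi_\gamma(L_\beta)$. By \eqref{eq:hikita} and the existence of $\vac$, we have $\mathcal B_m=\C$ and $h-h(\gamma)\in\cA_m\cJ$. The map $\cA_m/\cA_m\cJ\to M$ is an isomorphism on the generalized eigenspace of $h$ with eigenvalue $h(\gamma)$. Hence the eigenvalues of $h$ on its kernel and cokernel lie in $h(\gamma)+\Z_{<0}$. If either were nonzero, an eigenvector with the largest eigenvalue would be killed by $\cJ$, and so by $h-h(\gamma)$. This is absurd, so $M=\cA_m/\cA_m\cJ$.

Let $C$ be the quotient of $\Hom(L_\gamma,-)$ by the morphisms factoring through the $L_{\gamma+\nu}$, and let $C_k=C/C\fm_\gamma^k$. The module corresponding to $C_k$ is generated by the class of the identity of $L_\gamma$. This class is killed by every $\cA(\nu)$, since $C_k(L_{\gamma+\nu})=0$. By Lemma \ref{lemma:minuscule} it is killed by $\cJ$. So we have surjections $M\to C_k\to M$ whose composite is the identity, and $C_k=\Phi_\gamma$ for all $k$. Each $C(K)$ is graded and bounded below, so $C=\Phi_\gamma$.
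\end{proof}

\subsection{Large masses}\label{sect:large}

Let $\lambda$ be a cocharacter of $T\times\sA$. Write $\bG^\lambda$ and $\bN^\lambda$ for its fixed points, and $L^\lambda_\beta$ for Lusztig's complexes of this pair. Define hyperbolic restriction by
\[
\Res_\lambda=q_!i^*,\qquad \bN\xleftarrow{\ i\ }\bN_{\lambda\le0}\xrightarrow{\ q\ }\bN^\lambda .
\]
Call $\beta$ \emph{$\lambda$-deep} if $\chi(\beta)\chi(\lambda)>0$ for every weight $\chi$ of $\bN\oplus\bg$ with $\chi(\lambda)\ne0$. The next lemma is standard.

\begin{lemma}\label{lemma:braden}
\begin{enumerate}
\item The complex $\Res_\lambda L_\beta$ is a sum of shifts of complexes $L^\lambda_{\beta'}$ with $\beta'\in\beta+\Lambda$.
\item Let $\beta$ be $\lambda$-deep. On sums of shifts of summands of Lusztig's complexes, there is a natural isomorphism, up to a shift,
\[
\Hom(L_\beta,K)\simeq\Hom(L^\lambda_\beta,\Res_\lambda K).
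\]
\end{enumerate}
\end{lemma}

\begin{proof}
1. This is Lusztig's restriction formula \cite[Section 9.2]{Lus}. The components of the $\lambda$-fixed locus in $Y_\beta$ are the varieties $Y^\lambda_{w\beta}$, with $w$ in the Weyl group of $\bG$. Their repelling sets are affine space bundles over them, and these stratify $\pi_\beta^{-1}(\bN_{\lambda\le0})$. The resulting filtration of $\Res_\lambda L_\beta$ splits by purity. Finally $w\beta\in\beta+\Lambda$, since the roots of $\bG$ are integral on $\beta$.

2. By adjunction, the left side is the $\bG^\beta$-equivariant cohomology of the $!$-restriction of $K$ to $\bN_{\beta\ge0}$. Since $\beta$ is deep,
\[
\bG^\beta\subset\bG^\lambda,\qquad\bN_{\beta\ge0}=\bN^\lambda_{\beta\ge0}\oplus\bN_{\lambda>0}.
\]
Let $i_+$ and $q_+$ be the inclusion and projection for $\bN_{\lambda\ge0}$. By base change, the left side is $\Hom(L^\lambda_\beta,q_{+*}i_+^!K)$. Lusztig's complexes are $\lambda$-equivariant, so Braden's theorem \cite{Bra} gives a natural isomorphism $q_{+*}i_+^!K\simeq\Res_\lambda K$.
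\end{proof}

Return to an arbitrary $X$, and let $\gamma=\gamma_p(m)\in\cc$. Note that $\bG$ and $\bN$ do not change if a cocharacter of $\sA$ is added to $\cc$.

\begin{prop}\label{prop:large}
Let $\sigma$ be generic. Suppose that $\gamma$ and all $\gamma+\nu$ with $\nu\in\Lambda_1$ are $\tilde\sigma$-deep. Then \textnormal{(P)} holds for every $K\in\cL(\cc+k\sigma)$ and every $k\in\Z$.
\end{prop}

\begin{proof}
Put $G'=\bG^{\tilde\sigma}$ and $N'=\bN^{\tilde\sigma}$. These are the fixed points of $\sA$ in $G$ and $N$. Decomposing $V$ and $W$ into $\sA$-weight spaces exhibits $(G',N')$ as the data of another quiver, with the same stability condition. Its Nakajima variety $X'$ embeds in $X^\sA$, contains $p$, and is connected. So $X'$ is a point.

Mark the objects attached to $X'$ at mass zero by a prime. Its highest weight is $\gamma'=d\rho(0,1)\in\Lambda$. Both $\gamma-\gamma'$ and $\tilde\sigma$ act trivially on $N'\oplus\mathfrak g'$. By Lemma \ref{lemma:braden}, $\Res=\Res_{\tilde\sigma}$ therefore maps $\cL(\cc+k\sigma)$ to $\cL'(\Lambda)$, and
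\begin{equation}\label{eq:adj}
\Hom(L_{\gamma+\nu},K)\simeq\Hom(L'_{\gamma'+\nu},\Res K)\qquad(\nu\in\Lambda_1\cup\{0\}).
\end{equation}
Next, we have
\[
x_0+\bN_{\gamma<0}=(x_0+N'_{\gamma'<0})\times\bN_{\tilde\sigma<0},
\]
and $y_0$ vanishes on the second factor. Base change gives $\Phi_\gamma(K)\simeq\Phi'_{\gamma'}(\Res K)$.

We obtain a natural transformation
\[
\Hom(L_\gamma,K)\simeq\Hom(L'_{\gamma'},\Res K)\longrightarrow\Phi'_{\gamma'}(\Res K)\simeq\Phi_\gamma(K).
\]
It is surjective by Lemma \ref{lemma:point}. By the Yoneda lemma it is given by an element of the line $\Phi_\gamma(L_\gamma)$. So it is a nonzero multiple of $u\mapsto u\cdot\vac$.

By Lemma \ref{lemma:point} again, its kernel is spanned by the images of precomposition with morphisms $L'_{\gamma'}\to L'_{\gamma'+\nu}$. Under \eqref{eq:adj}, each such precomposition is a natural transformation $\Hom(L_{\gamma+\nu},-)\to\Hom(L_\gamma,-)$. By the Yoneda lemma it comes from a morphism $L_\gamma\to L_{\gamma+\nu}$.
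\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part 2]
Choose a generic $\sigma$ as at the end of Section \ref{sect:nak}. Let $\chi$ be a weight of $\bN\oplus\bg$ whose restriction to $\sT$ is $\omega+k\hbar$ with $\omega\ne0$. Then $\omega(m)$ is an integer, and $|\omega(m)|\ge|k|+2$ by \eqref{eq:regular}. Since $|\chi(\nu)|\le1$, the number
\[
\chi(\gamma+\nu)=\omega(m)+k+\chi(\nu)
\]
has the sign of $\omega(\sigma)$ for $\nu\in\Lambda_1\cup\{0\}$. So Proposition \ref{prop:large} applies.

By the surjectivity in (P), each $\Phi_\gamma(L_\beta)$ lies in one parity. By Proposition \ref{prop:local}, the module $(\HH_p)_m$ corresponds to $\Phi_\gamma$ and is generated by $\vac$. The representation corresponding to $\Delta_m(p)$ is a quotient of $\Hom(L_\gamma,-)$ which vanishes on each $L_{\gamma+\nu}$. By the second half of (P), its map to $\Phi_\gamma$ is injective.
\end{proof}

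\subsection{Moving the mass}\label{sect:move}

Now let $m$ be convex at $p$, and fix a generic $\sigma$ satisfying \eqref{eq:convex}. Put $\gamma_t=\gamma+t\tilde\sigma$ for real $t\ge0$. Formula \eqref{eq:Phi} defines $\Phi_{\gamma_t}$ for every such $t$. In this section, subscripts refer to eigenvalues of $\gamma_t$.

Consider the $\sT$-stable subspaces
\[
\fk=\{a\in\bg:ay_0=0\},\qquad \bN^\perp=\{x\in\bN:\langle y_0,\bg x\rangle=0\}.
\]
The moment map equation says that $x_0\in\bN^\perp$, and $\fk$ preserves $\bN^\perp$. The map $a\mapsto ax_0$ embeds $\fk$ in $\bN^\perp$, because $G$ acts freely on stable pairs. Put $E=\bN^\perp/\fk x_0$. The map $x\mapsto(x,0)$ embeds $E$ in $T_pX$. Finally, $\langle y_0,ax\rangle$ pairs the eigenspace $(\bN/\bN^\perp)_j$ perfectly with $(\bg/\fk)_{-1-j}$.

\begin{lemma}\label{lemma:exchange}
The functors $\Psi_t=\Phi_{\gamma_t}[2\dim\fk_{<0}]$ on $D^b_\bG(\bN)$ are isomorphic for all $t\ge0$. For integers $t\ge0$, the degree of the line $\Psi_t(L_{\gamma_t})$ does not depend on $t$.
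\end{lemma}

\begin{proof}
It suffices to compare $t$ with a nearby $t'\ge0$. Let a star denote the part of a space on which $(t'-t)\tilde\sigma$ is negative. Then $\bN_{\gamma_{t'}<0}=\bN_{<0}\oplus\bN_0^\star$. By convexity, a weight of $E$ is either nonnegative on $\gamma$ and positive on $\sigma$, or negative on both. Hence $E_0=0$ for $t>0$, and $E_0^\star=0$ in all cases.

Project $x_0+\bN_0^\star+\bN_{<0}$ to $x_0+\bN_0^\star$. For $a\in\bg_{-1}$, the element $\exp(sa)$ preserves the fiber over a point $x'$. It adds $s\langle y_0,ax'\rangle$ to the function $\langle y_0,x\rangle$. By Lemma \ref{lemma:half}, we may restrict to the fibers over
\[
D=x_0+(\bN^\perp)^\star_0=x_0+\fk_0^\star x_0 ,
\]
where the second equality holds because $E_0^\star=0$.

The unipotent group $\exp\fk_0^\star$ preserves $D$, $\bN_{<0}$ and $y_0$. The orbit of $x_0$ under this group is free, closed, and of dimension $\dim D$. So it is all of $D$. The remaining set is therefore the product of $\exp\fk_0^\star$ with the set that defines $\Phi_{\gamma_t}$. Since $K$ is equivariant, we get
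\[
\Phi_{\gamma_{t'}}(K)\simeq\Phi_{\gamma_t}(K)[-2\dim\fk_0^\star],
\]
naturally in $K$. This says that $\Psi_{t'}\simeq\Psi_t$.

Let $t$ be an integer. The pairing above gives
\[
\dim\bN_{\ge0}=\dim\fk_{\ge0}+\dim E_{\ge0}+\dim(\bg/\fk)_{<0}.
\]
By part 3 of Proposition \ref{prop:local}, the degree of $\Psi_t(L_{\gamma_t})$ is
\[
\dim\bg_{<0}-\dim\bN_{\ge0}-2\dim\fk_{<0}=-\dim\fk-\dim E_{\ge0}.
\]
This is independent of $t$ by convexity.
\end{proof}

From now on we write $\Psi_p$ for this common functor.

\begin{proof}[Proof of Theorem \ref{thm:main}, part 1]
Take an integer $n$ so large that Proposition \ref{prop:large} applies to $\gamma_n=\gamma_p(m+n\sigma)$. Since $\Psi_p(L_{\gamma_n})$ is a line, exactly one simple summand of $L_{\gamma_n}$ is not killed by $\Psi_p$. It occurs only once, so by the symmetry of multiplicities it occurs without shift. Call this perverse sheaf $K_p$. In the same way $L_\gamma$ has a distinguished simple perverse summand $K'_p$.

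By Proposition \ref{prop:large} with $K=L_\gamma$, some homogeneous morphism $L_{\gamma_n}\to L_\gamma$ induces a nonzero map on $\Psi_p$. By Lemma \ref{lemma:exchange} it has degree zero. Its component $K_p\to K'_p$ is a nonzero map of simple perverse sheaves, hence an isomorphism.

For $K\in\cL(\cc)$, property (P) for $\gamma_n$ shows that $\Hom(K_p,K)\to\Psi_p(K)$ is surjective. We have just seen that $K_p$ is also the summand of $L_\gamma$ which carries $\vac$. So $\Hom(L_\gamma,K)\to\Phi_\gamma(K)$ is surjective. In particular each $\Phi_\gamma(L_\beta)$ lies in one parity, and Proposition \ref{prop:local} finishes the proof.
\end{proof}

\subsection{Finitely many fixed points}\label{sect:finite}

Assume that $X^\sA$ is finite. Let $\sigma$ be generic and satisfy \eqref{eq:convex} at all fixed points. Put $m'=m+n\sigma$ and $\cc'=\cc+n\sigma$, with $n$ so large that Proposition \ref{prop:large} applies at $m'$ to every fixed point. It remains to transfer the relations in (P) from $m'$ to $m$.

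Let $\mathcal P$ be the set of fixed points $q$ with a representative for which $\gamma_q(m)\in\cc$, or equivalently $\gamma_q(m')\in\cc'$. For $q\in\mathcal P$, Section \ref{sect:move} gives a functor $\Psi_q$ and a simple perverse sheaf $K_q$. The latter is a summand of both $L_{\gamma_q(m)}$ and $L_{\gamma_q(m')}$. Write $h_q=h(\gamma_q(m))$ and $h'_q=h(\gamma_q(m'))$. Since $\Psi_q(K_q)\ne0$, part 3 of Proposition \ref{prop:local} gives
\begin{equation}\label{eq:bound}
K_q\text{ occurs in }L_\beta,\ \beta\in\cc'\quad\Longrightarrow\quad h(\beta)\le h'_q .
\end{equation}
Call a simple perverse sheaf in $\cL(\cc')$ \emph{unbounded} if it occurs in $L_\beta$ for $\beta\in\cc'$ with $h(\beta)$ arbitrarily large.

\begin{lemma}\label{lemma:simples}
For $n$ large, every simple perverse sheaf $K\in\cL(\cc')$ is unbounded or equals some $K_q$.
\end{lemma}

\begin{proof}
If two fixed points have conjugate lifts $\tilde\sigma$, they lie on the same variety $X'$ from the proof of Proposition \ref{prop:large}, so they coincide. Hence for $n$ large the weights $\gamma_q(m')$, $q\in X^\sA$, are distinct modulo $\mathfrak S$. Each is a character of $\mathcal B_{m'}$, realized on a vacuum vector. There are $|X^\sA|=\dim H^\bullet(X)$ of them, so by \eqref{eq:hikita} there are no others.

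If $K$ is not unbounded, the simple module $S_K$ has a largest $h$-eigenvalue. It therefore contains a $\Gamma$-eigenvector killed by $\cJ$, and is a quotient of $\Delta_{m'}(q)$ for some $q\in\mathcal P$. This Verma module is generated by its value on $K_q$. So $S_K(K_q)\ne0$, and $K=K_q$.
\end{proof}

\begin{lemma}\label{lemma:unbounded}
Let $K'$ be unbounded and let $K\in\cL(\cc)$. Every morphism $K'\to K$ factors through a sum of shifts of complexes $L_\beta$ with $\beta\in\cc$ and $h(\beta)>h_p$.
\end{lemma}

\begin{proof}
The complex $L_\beta$ depends only on the set of weights of $\bN\oplus\bg$ which are nonnegative on $\beta$. There are finitely many such sets, and each is realized on the lattice points of a rational polyhedron. So $K'$ occurs in $L_\beta$ throughout one polyhedron on which $h$ is unbounded above. The recession cone of this polyhedron contains some $\lambda\in\Lambda$ with $h(\lambda)>0$. Adding a large multiple of $\lambda$, we find a $\lambda$-deep $\beta_0\in\cc'$ such that $K'$ occurs in $L_{\beta_0}$.

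It is enough to treat a morphism $u:L_{\beta_0}\to K$, where $K=L_\beta$ for some $\beta\in\cc$. By Lemma \ref{lemma:braden}, $\Res_\lambda K$ is a sum of shifts of complexes $L^\lambda_{\beta_j}$ with $\beta_j\in\cc$. Adding a multiple of $\lambda$ to $\beta_j$ does not change $L^\lambda_{\beta_j}$. We may therefore assume that each $\beta_j$ is $\lambda$-deep and has $h(\beta_j)>h_p$. For a suitable sum $L$ of shifts of the $L_{\beta_j}$, the same lemma gives
\[
\Hom(L,-)\simeq\Hom(\Res_\lambda K,\Res_\lambda-).
\]
Let $e:L\to K$ correspond to the identity of $\Res_\lambda K$. The morphism $u$ corresponds to a morphism $L^\lambda_{\beta_0}\to\Res_\lambda K$. Precomposition with the latter is a natural transformation $\Hom(L,-)\to\Hom(L_{\beta_0},-)$ which sends $e$ to $u$. By the Yoneda lemma, $u$ factors through $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part 3]
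Let $\Delta$ be the representation of $\cL(\cc)$ corresponding to $\Delta_m(p)$. By Lemma \ref{lemma:minuscule}, $\Delta(L_\gamma)$ is a line, and $\Delta(L_\beta)=0$ for all other $\beta$ with $h(\beta)\ge h_p$. Since $\Delta$ surjects onto $\Psi_p$, this line is $\Delta(K_p)$. Let $v$ span it. Then $v$ generates $\Delta$. By Lemma \ref{lemma:unbounded}, $v$ is killed by every morphism in $\cL(\cc)$ which factors through an unbounded sheaf.

We claim that $\Delta(K_q)=0$ whenever $h'_q>h'_p$. Suppose not, and take a counterexample $q$ with $h'_q$ maximal. By \eqref{eq:bound} we have $K_q\ne K_p$. Since $K_q$ is a summand of $L_{\gamma_q(m)}$ and $\Delta(K_q)\ne0$, it follows that $h_q<h_p$. Part 3 of Proposition \ref{prop:local}, applied to $q$ and $m$, now gives $\Psi_q(L_\gamma)=0$.

By (P) for $q$ and $m'$, every morphism $L_{\gamma_q(m')}\to L_\gamma$ is then a sum of morphisms factoring through the complexes $L_{\gamma_q(m')+\nu}$. By Verdier duality the same is true in the opposite direction, and in particular for all morphisms $K_p\to K_q$. By Lemma \ref{lemma:simples} and \eqref{eq:bound}, a simple summand of $L_{\gamma_q(m')+\nu}$ is either unbounded or of the form $K_r$ with $h'_r>h'_q$. In the second case $\Delta(K_r)=0$ by the choice of $q$. So every morphism $K_p\to K_q$ kills $v$. Hence $\Delta(K_q)=0$, a contradiction.

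Finally, let $u:K_p\to K$ be a morphism in $\cL(\cc)$ with $u\cdot\vac=0$. By (P) for $p$ and $m'$, it is a sum of morphisms factoring through simple summands of the $L_{\gamma_p(m')+\nu}$. Each of these summands is unbounded or of the form $K_q$ with $h'_q>h'_p$. So $uv=0$, and $\Delta\to\Psi_p$ is injective.
\end{proof}

\subsection{Consequences and examples}\label{sect:examples}

\begin{cor}
Assume the hypothesis of part 2 or part 3 of Theorem \ref{thm:main}.
\begin{enumerate}
\item The degree $d$ part of $\Delta_m(p)$ has dimension $\chi(\QM^p_d,\varphi)$. In particular, the character of the Verma module does not depend on $m$.
\item The fiber at $(m,1)$ of the ordinary critical cohomology $\bigoplus_dH^\bullet_\sT(\QM^p_d,\varphi)$ is the graded dual of $\Delta_m(p)$.
\item Under the hypothesis of part 3, the simple quotient of $\Delta_m(q)$, $q\in\mathcal P$, occurs in $\Delta_m(p)$ with multiplicity $\dim\Psi_p(K_q)$.
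\end{enumerate}
\end{cor}

\begin{proof}
Near $(m,1)$ the module $\HH_{p,d}$ is free. It is also even there, because its fiber is generated from $\vac$. So its rank is the Euler characteristic, which proves 1. Freeness and the self-duality of $\varphi$ give 2. For 3, evaluation at $K_q$ is an exact functor. It is one-dimensional on $S_{K_q}$ and vanishes on the other simple modules.
\end{proof}

\subsubsection{Example: the Hilbert scheme}

At a monomial ideal, a box with arm $a$ and leg $l$ contributes the tangent weights $w=(l+1)t_1-at_2$ and $-w-\hbar$. Put $b=a+l+1$, so that $0\le a<b\le n$. The restriction of $w$ to $\mathfrak a$ is $bt_1$, and $w(m,1)=bc+a$.

If $c\ge0$, all the numbers $bc+a$ are nonnegative, and \eqref{eq:convex} holds for any $\sigma$ with $t_1(\sigma)>0$. If $c\le-1$ they are all negative, and \eqref{eq:convex} holds with $t_1(\sigma)<0$. For any other $c$ allowed in Theorem \ref{thm:hilb}, none of them is an integer. So $m$ is convex at $X^\sA$ in every case, and Theorem \ref{thm:hilb} follows from part 3 of Theorem \ref{thm:main}.

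\subsubsection{Example: a mass which must be excluded}\label{sect:hexagon}

Let $Q$ have two vertices and three edges from $2$ to $1$. Take $V_1=V_2=W_2=\C^3$ and $W_1=0$. Define $p$ by $x_0=0$, $\jmath_2=1$, and by letting $\xi_{3,e}:V_1\to V_2$ be the projection onto the $e$-th coordinate. This pair is stable and fixed by $\sA$. Here $\dim G'=\dim N'=6$, so $p$ is isolated in $X^\sA$.

Let $m$ act on $N$ by the scalar $-1$. Then $(m,1)$ acts trivially on $N^*$, so $\gamma=m$, $\bG=G$ and $\bN_{\gamma<0}=N$. Take $\beta=\gamma-(1,1,0;1,0,0)$. Then $G/P_\beta$ parameterizes a line $S_1\subset V_1$ and a plane $S_2\subset V_2$. The variety $Z_\beta$ is the vector bundle over it with fiber $\Hom(V_2/S_2,S_1)^{\oplus3}$.

The function $f$ is linear on the fibers. It vanishes on a fiber exactly when $\xi_{3,e}S_1\subset S_2$ for all $e$, that is, over
\[
C=\{([u],[u'])\in\mathbb P^2\times\mathbb P^2:\ u_1u_1'=u_2u_2'=u_3u_3'=0\}.
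\]
By Lemma \ref{lemma:half}, $H^\bullet_{c,\sT}(Z_\beta^+)$ is an even shift of $H^\bullet_\sT(C)$. The curve $C$ is a cycle of six lines and has a fixed point, so $H^1_\sT(C)\ne0$. By \eqref{eq:restrict} and \eqref{eq:split}, the fiber $(\HH_p)_m$ has a nonzero odd part in degree $d=(2,1)$.

Since $\cA$ and $\vac$ are even, $(\HH_p)_m$ is the direct sum of two nonzero submodules, its even and odd parts. So it is not a quotient of a Verma module, and the convexity hypothesis cannot be dropped from Theorem \ref{thm:main}.

\end{document}
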